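# The Skolem Problem over a fixed group of roots, and p-adic zeros with less than Schanuel's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the p-adic Schanuel Conjecture, Bacik, Ouaknine, Purser and Worrell compute the p-adic zeros of a linear recurrence sequence and decide whether two coprime sequences have a common integer zero. They leave open how to decide whether a p-adic zero is rational.

We prove unconditionally that, for every multiplicative group Γ of finite rank, the integer zeros and the rational p-adic zeros are computable for all sequences with characteristic roots in Γ. The order is unbounded and repeated roots are allowed. We also show that all p-adic zeros of arbitrary sequences are computable if Schanuel's inequality holds merely up to an additive constant. At any fixed order, a small linear loss is allowed too. The algorithms use finitely many constants whose existence is proved non-constructively.

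## 1. Introduction

A linear recurrence sequence (LRS) of algebraic numbers has the form
$$u_n=\sum_{i=1}^k q_i(n)\lambda_i^n,$$
with distinct nonzero *characteristic roots* $\lambda_i$ and nonzero polynomials $q_i$. It is *simple* if all $q_i$ are constant. It is *non-degenerate* if it is nonzero and no ratio $\lambda_i/\lambda_j$ with $i\ne j$ is a root of unity. The Skolem Problem asks whether some $u_n$ is zero.

Let $u$ be a non-degenerate integer LRS, and let $p$ be a prime not dividing the last coefficient of its recurrence. Choose $N$ with $v_p(\lambda_i^N-1)>1/(p-1)$ for all $i$. The *p-adic zeros* of $u$ are the zeros in $\mathbb Z_p$ of the interpolants
$$f_\ell(x)=\sum_i q_i(Nx+\ell)\lambda_i^\ell\exp(x\log\lambda_i^N),\qquad 0\le \ell<N.$$
The problem $\mathtt{FSP}(\mathbb Z_p)$ is to isolate all these zeros and approximate them to any precision. Solving it also decides whether a p-adic zero exists.

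### Previous results

Assuming the p-adic Schanuel Conjecture, Bacik, Ouaknine, Purser and Worrell [1] prove two theorems.

* **(I)** $\mathtt{FSP}(\mathbb Z_p)$ is computable. This is their main theorem. The decision version also follows, under the same conjecture, from Mariaule [14].
* **(II)** One can decide whether two coprime LRS have a common integer zero (the Simultaneous Skolem Problem).

They note that their method cannot tell in general whether a p-adic zero is rational. Bacik [3] has since proved a local-global principle for coprime sequences, again under the same conjecture.

Unconditionally, the Skolem Problem is decidable up to order four, and under restrictions on the dominant roots [2, 15, 20]. Bacik and Varonka [4] decide the simultaneous problems arising from target subspaces whose dimension is logarithmic in that of the orbit.

Conditionally, the Skolem Problem is decidable for simple LRS under the Skolem and p-adic Schanuel conjectures [5]. It is decidable for all LRS under a strengthened Cramér conjecture [12].

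### New results

For a subgroup $\Gamma\le\overline{\mathbb Q}^{\times}$, a *Γ-sequence* is an LRS of algebraic numbers, of any order, whose characteristic roots lie in Γ.

**Theorem 1 (unconditional).** *For every Γ of finite rank there are algorithms for the following tasks.*

* **(a)** *Given a Γ-sequence, compute its zero set in $\mathbb Z$. In particular, the Skolem and Simultaneous Skolem Problems are decidable for Γ-sequences.*
* **(b)** *Given a non-degenerate integer Γ-sequence and a prime $p$ as above, compute all its rational p-adic zeros.*
* **(c)** *Fix a complex or p-adic absolute value $\|\cdot\|$ on $\overline{\mathbb Q}$. Given a non-degenerate Γ-sequence and a rational $\varepsilon>0$, compute $B$ such that*
$$\|u_n\|\ge e^{-\varepsilon n}\max_i\|\lambda_i\|^n\qquad\text{for all } n\ge B.$$
* **(d)** *Given a simple integer Γ-sequence, decide whether $u_n\ge0$ for all $n\ge0$.*

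For example, one algorithm handles all integer LRS whose characteristic polynomial splits in a fixed number field and whose last coefficient has prime factors in a fixed finite set. For Γ-sequences, part (a) removes both the conjecture and the coprimality assumption from (II). Part (b) supplies the missing rationality test.

The next theorem strengthens (I). Fix $p$ and put $\mathcal D=\{x\in\overline{\mathbb Q}_p:v_p(x)>1/(p-1)\}$.

> **Hypothesis $\mathrm S_p(\epsilon)$.** There is a constant $c$ such that, for all $n$ and all $\mathbb Q$-linearly independent $x_1,\dots,x_n\in\mathcal D$,
> $$\operatorname{trdeg}\mathbb Q(x_1,\dots,x_n,\exp x_1,\dots,\exp x_n)\ge(1-\epsilon)n-c.$$

Schanuel's inequality is the case $\epsilon=c=0$. The hypothesis allows that inequality to fail. For $\epsilon>0$ it even allows infinitely many independent counterexamples.

**Theorem 2.** *Fix a prime $p$.*

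* **(a)** *Under $\mathrm S_p(0)$, $\mathtt{FSP}(\mathbb Z_p)$ is computable, with multiplicities.*
* **(b)** *Under $\mathrm S_p\big(1/(2d+2)\big)$, the same holds for LRS of order at most $d$.*
* **(c)** *In either case, for Γ-sequences with Γ fixed of finite rank, one can also decide whether each zero is rational, and find its value if so.*

Our method also solves unit equations in arbitrarily many unknowns. Here $h$ is the absolute logarithmic height.

**Theorem 3 (unconditional).** *Fix a number field $K$ and a finite set $S$ of places containing the archimedean ones. There is a computable function $c(k)$ with the following property. Suppose $a_1x_1+\dots+a_kx_k=0$, where $a_i\in K^\times$, the $x_i$ are $S$-units, and no nonempty proper subsum vanishes. Then*
$$\max_{i,j}h(x_i/x_j)\le c(k)\big(1+h(a_1:\dots:a_k)\big).$$

For each single $k$, such a constant can be obtained from the Subspace Theorem with moving targets [19]. Unbounded order requires infinitely many of these ineffective constants. The new point is that they can be chosen to form a computable sequence.

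### Limitations

The algorithms in Theorems 1 and 3 contain two integers that depend on the group, and in Theorem 1(c) on the absolute value. We prove that these integers exist, but we do not know how to compute them. We therefore do not decide the Skolem Problem when Γ is part of the input.

Theorem 2 remains conditional and also uses finitely many constants. Under the full Schanuel conjecture, parts (a) and (b) need no such constants and are uniform in $p$. This recovers (I).

### Method

We show that large cancellations in sums of $S$-units occur at no more than $|S|^2$ widely separated heights. The meanings of "large" and "widely" depend computably on the number of terms, while **the bound $|S|^2$ does not depend on it at all**. An algorithm can then search until it has seen the maximal number of such heights, at which point it knows that none lies beyond them.

The Diophantine argument follows the scheme of Thue, Siegel and Roth. The choice of monomials is an elementary version of a construction of Vojta and Faltings [10, 21]; see Rémond [17] for tori. Lemma 4 is a weak form of Faltings's product theorem [9, 10], which we prove directly. The search argument is of a kind familiar in computability theory; compare [8].

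Theorem 2 combines zero certificates in the style of Macintyre–Wilkie and Richardson [13, 18] with the predimension idea of Hrushovski and Zilber, for which see [11].

## 2. Heights and a Roth lemma

In Sections 2–4, fix $K$ and $S$ as in Theorem 3. Let $U$ be the group of $S$-units and let $s=|S|$.

Normalise the absolute values of $K$ so that the product formula holds and $h(x)=\sum_v\log^+|x|_v$. Then
$$|x_1+\dots+x_N|_v\le N^{\epsilon_v}\max_i|x_i|_v,$$
where $\epsilon_v\geq 0$, $\epsilon_v=0$ at finite places, and $\sum_v\epsilon_v=1$. For $x\ne0$ we have Liouville's inequality $\big|\log|x|_v\big|\le h(x)$. For $x\in U$, some $v\in S$ satisfies $\log|x|_v\ge h(x)/s$.

For a nonzero polynomial, vector or matrix $F$, let $|F|_v$ be the largest absolute value of a coefficient. Put $h(F)=\sum_v\log|F|_v$, which is invariant under scaling. If some coefficient is 1, then $0\le\log|F|_v\le h(F)$ for every $v$.

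We use two standard facts [7, §§1.6 and 2.9].

**Mahler height.** Define $\mathsf m(F)$ like $h(F)$, but using the Mahler measure at archimedean places. It is nonnegative, zero on constants, and additive on products. With $e(F)=\sum_j\deg_{X_j}F$, we have
$$|\mathsf m(F)-h(F)|\le e(F).$$

**Siegel's lemma (Bombieri–Vaaler).** A nonzero $N_2\times N_1$ matrix $\mathcal A$ over $K$, with $N_2<N_1$, has a nonzero kernel vector $x\in K^{N_1}$ with
$$h(x)\le\frac{N_2}{N_1-N_2}\Big(h(\mathcal A)+\tfrac12\log N_1\Big)+\frac{\log|\operatorname{disc}K|}{2[K:\mathbb Q]}.$$

Now fix a point $\xi$ with coordinates in $K$, a number $\eta>0$, and weights $\omega_j\ge1/\eta$ for the variables. For $F\ne0$, let $\operatorname{ord}F$ be the least value of $\sum_j\omega_j\tau_j$ over the monomials $(X-\xi)^\tau$ occurring in the Taylor expansion of $F$ at $\xi$. Put
$$\deg_\omega F=\sum_j\omega_j\deg_{X_j}F,\qquad t(F)=\deg_\omega F+\mathsf m(F)/\eta.$$
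Both $\operatorname{ord}$ and $t$ are additive on products. Also
$$e(F)\le\eta\deg_\omega F,\qquad h(F)\le\eta\,t(F).\tag{1}$$

**Lemma 4.** *Let $F$ be a nonconstant polynomial over $K$ involving at most $M$ variables. Suppose $t(F)\le A\operatorname{ord}F$, where $A\ge1$. Then there is a nonconstant polynomial $G$ over $K$ such that $G(\xi)=0$ and*
$$t(G)\le(128A)^{2^M}\omega_j\quad\text{for every variable }X_j\text{ occurring in }G.$$

*Proof.* We use induction on $M$. The case $M=0$ is vacuous.

By additivity, some irreducible factor $G$ of $F$ satisfies $0<t(G)\le A\beta$, where $\beta=\operatorname{ord}G$. In particular $G(\xi)=0$. Let $X_j$ have least weight among the variables occurring in $G$. If $\beta\le2\omega_j$, then $t(G)\le2A\omega_j$ and we are done.

Suppose $\beta>2\omega_j$. Then $G$ and $\partial_jG$ both have order at least $\beta/2$. Put
$$a=\deg_{X_j}G,\qquad R=\operatorname{Res}_{X_j}(G,\partial_jG).$$
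Since $G$ is irreducible and the characteristic is zero, $R\ne0$.

*The order of $R$.* The resultant is invariant under translation, so we may form the Sylvester matrix using powers of $X_j-\xi_j$. For $0\le i\le2a-2$, every entry in the column of $(X_j-\xi_j)^i$ has order at least $\max(0,\beta/2-i\omega_j)$.

Since $a\omega_j\le t(G)\le A\beta$, this order is at least $\beta/4$ when $0\le i\le a/(4A)$. There are at least $a/(4A)$ such columns. Hence
$$\operatorname{ord}R\ge \frac{a\beta}{16A}>0,$$
and in particular $R$ is nonconstant.

*The size of $R$.* Now use the untranslated Sylvester matrix. It gives $\deg_\omega R\le2a\deg_\omega G$.

The polynomial $G$ has at most $2^{e(G)}$ terms. At archimedean places, bound the determinant on the unit torus by the product of the $\ell^1$-norms of its rows. At finite places, use the ultrametric inequality. This gives
$$\mathsf m(R)\le2a\big(h(G)+e(G)\log2+\log a\big)\le2a\big(\mathsf m(G)+3e(G)\big).$$
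By (1),
$$t(R)\le8a\,t(G)\le8aA\beta\le128A^2\operatorname{ord}R.$$
The polynomial $R$ involves at most $M-1$ variables. The induction hypothesis finishes the proof, because $(128\cdot128A^2)^{2^{M-1}}=(128A)^{2^M}$. ∎

## 3. Cancellations

**Definition.** Let $D\ge1$ be an integer, let $0<\eta\le1$, and let $n\ge1/\eta$ be an integer. A *$(D,\eta)$-cancellation at scale $n$* is a triple $(Q,\xi,v)$ of the following kind. We have $v\in S$ and $\xi\in U^k$ with $k\le D$. The polynomial $Q=\sum c_\mu X^\mu\in K[X_1,\dots,X_k]$ is nonzero, of total degree at most $D$. Finally:

* **(C1)** $h(\xi_j)\le Dn$ for all $j$, and $h(Q)\le\eta n$.
* **(C2)** $h(\xi^{\mu-\nu})\ge n/D$ for all distinct $\mu,\nu$ in the support of $Q$.
* **(C3)** $|Q(\xi)|_v\le e^{-n/D}\max_\mu|c_\mu\xi^\mu|_v$.

We call $k$ the *dimension*. By (C3), $Q$ has at least two terms, so $k\ge1$. Conditions (C1)–(C3) are unaffected by multiplying $Q$ by a monomial or a nonzero scalar.

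A sequence of scales is *$\eta$-spaced* if each term after the first is at least $1/\eta$ times its predecessor. Increasing $D$ or $\eta$ only weakens all these requirements.

The first two lemmas lower the dimension.

**Lemma 5.** *Given $D$ and $E$, one can compute $D'\ge D$ with the following property. Let $\theta\le1/D'$, and let $(Q,\xi,v)$ be a $(D,\theta)$-cancellation of dimension $k$ at scale $n$. Suppose $h(\xi^b)\le\theta n$ for some $b\in\mathbb Z^k$ with $0<\|b\|_\infty\le E$. Then there is a $(D',D'\theta)$-cancellation of dimension $k-1$ at scale $n$.*

*Proof.* We may assume that $b$ is primitive. Extend it to a basis of $\mathbb Z^k$, make the corresponding monomial change of variables, and multiply $Q$ by a monomial to clear denominators. There are finitely many possibilities for $k$ and $b$. So, for a computable $D_1\ge D$, we obtain a $(D_1,\theta)$-cancellation with $h(\xi_k)\le\theta n$.

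Take $D'=2D_1^2$, and put
$$Q'=Q(X_1,\dots,X_{k-1},\xi_k),\qquad \xi'=(\xi_1,\dots,\xi_{k-1}).$$
Let $\mu\ne\nu$ lie in the support of $Q$, and obtain $\mu',\nu'$ by deleting their last entries. Then
$$h\big((\xi')^{\mu'-\nu'}\big)\ge n/D_1-D_1\theta n\ge n/(2D_1).$$
This gives (C2). It also shows that $\mu'\ne\nu'$, so no terms merge and (C3) is preserved. Finally,
$$h(Q')\le h(Q)+D_1h(\xi_k)\le D'\theta n.\qquad∎$$

**Lemma 6.** *Given $D$ and a rational $\kappa>0$, one can compute $D'\ge D$ with the following property. Let $\eta\le1/D'$, and let $(Q,\xi,v)$ be a $(D,\eta)$-cancellation of dimension $k$ at scale $n$. Suppose $\max_j\big|\log|\xi_j|_v\big|\ge\kappa n$. Then there is a $(D',\eta)$-cancellation of dimension less than $k$ at scale $n$.*

*Proof.* Choose a rational $g$ with $0<g\le1/D$ and $D!\,D^Dg<\kappa$. Let $\mu_0$ maximise $|\xi^\mu|_v$ on the support of $Q$, and call the maximum $\Omega$. Scale $Q$ so that $c_{\mu_0}=1$. Let $I$ be the set of $\mu$ in the support with $|\xi^\mu|_v\ge e^{-gn}\Omega$.

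For $\mu\in I$, the vector $\mu-\mu_0$ has entries in $[-D,D]$, and $\big|\log|\xi^{\mu-\mu_0}|_v\big|\le gn$. If $k$ of these vectors were linearly independent, Cramer's rule would give
$$\big|\log|\xi_j|_v\big|\le k!\,D^{k-1}gn<\kappa n\quad\text{for all }j,$$
contrary to assumption. So they generate a lattice of rank $k'<k$.

Put $Q_I=\sum_{\mu\in I}c_\mu X^\mu$. Both $Q(\xi)$ and each omitted term have absolute value at most $e^{(\eta-g)n}\Omega$ at $v$. The polynomial $Q$ has at most $4^D$ terms, and $\eta n\ge1$. Hence, if $\eta\le g/(4D+2)$,
$$|Q_I(\xi)|_v\le4^De^{(\eta-g)n}\Omega\le e^{-gn/2}\Omega.$$
Here $\Omega$ is the absolute value of a term of $Q_I(\xi)$.

Choose a basis $b_1,\dots,b_{k'}$ of the lattice. Write $X^{-\mu_0}Q_I$ as a Laurent polynomial in the $X^{b_j}$, clear denominators, and use the point $(\xi^{b_j})_j$. The height of the polynomial has not increased, and (C2) is inherited. There are finitely many possibilities for $k$, $I$ and $\mu_0$, so a suitable $D'\ge(4D+2)/g$ is computable. ∎

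The next lemma is the main step. It uses $s+1$ scales, whatever the value of $D$.

**Lemma 7.** *Given $D$, one can compute a rational $\kappa>0$ and an integer $E\ge D$ with the following property. Let $\eta\le1/E$, and let $n_1,\dots,n_{s+1}$ be $\eta$-spaced. For each $i$, let $(Q_i,\xi_i,v)$ be a $(D,\eta)$-cancellation at scale $n_i$, with the same place $v$. Suppose*
$$\big|\log|\xi_{ij}|_v\big|\le\kappa n_i\quad\text{for all }i,j.$$
*Then, for some $i$, there is a nonzero polynomial $G$ over $K$ with*
$$G(\xi_i)=0,\qquad\deg G\le E,\qquad h(G)\le E\eta n_i.$$

*Proof.* Put
$$r=s+1,\qquad q=4D^3(2srD+2r+2),$$
$$\kappa=q^{-r},\qquad\delta=q^{-rs},\qquad\sigma=\frac1{2D^2q^s}.$$
These choices give
$$\frac{\sigma}{2D}=(2srD+2r+2)\kappa.\tag{2}$$

Choose a positive integer $L$ such that all $L_i=L/n_i$ and $T_i=\sigma L_i$ are integers. Every constant implied by $O(\cdot)$ below is computable from $K$, $S$ and $D$ alone. Since $1\le L_i\le\eta L$, a factor $e^{O(L_1+\dots+L_r)}$ is $e^{O(\eta L)}$.

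Use a separate block of $k_i\le D$ variables for each $Q_i$, and put $\xi=(\xi_1,\dots,\xi_r)$. Let $\mathcal M$ be the set of monomials having total degree at most $L_i$ in block $i$, for every $i$. Put $N=|\mathcal M|$, so that $\log N=O(\eta L)$.

*Step 1: many monomials have similar values.* For $M\in\mathcal M$, the vector $(\log|M(\xi)|_w)_{w\in S}$ lies in $[-rDL,rDL]^S$. Divide this cube into $(q^r)^s=1/\delta$ equal cubes. By the pigeonhole principle, there are $\mathcal M'\subseteq\mathcal M$ with $|\mathcal M'|\ge\delta N$ and $M_0\in\mathcal M'$ such that
$$\log|M(\xi)/M_0(\xi)|_w\le2rD\kappa L\qquad(M\in\mathcal M',\ w\in S).\tag{3}$$
For $w\notin S$, the left side is zero.

*Step 2: an auxiliary polynomial.* Use the graded lexicographic order. Let $\Lambda_i$ be the leading monomial of $Q_i$, and scale $Q_i$ to have leading coefficient 1.

Among the monomials of degree at most $L_i$ in block $i$, the proportion divisible by $\Lambda_i^{T_i}$ is
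$$\prod_{j=1}^{k_i}\Big(1-\frac{T_i\deg Q_i}{L_i+j}\Big)\ge1-\sigma D^2.$$
Thus the proportion of $\mathcal M$ divisible by none of the $\Lambda_i^{T_i}$ is at most $(\sigma D^2)^r\le\delta/2$.

For every other $M\in\mathcal M$, choose $i$ with $\Lambda_i^{T_i}\mid M$, and put
$$B_M=(M/\Lambda_i^{T_i})\,Q_i^{T_i}.$$
This polynomial is supported on $\mathcal M$ and has leading monomial $M$. So the $B_M$ are linearly independent.

We seek $F=\sum x_MB_M\ne0$ supported on $\mathcal M'$. This imposes at most $(1-\delta)N$ linear equations on at least $(1-\delta/2)N$ unknowns. At a place $w$, all coefficients of the $B_M$ are bounded by
$$H_w=\prod_i\big(4^{D\epsilon_w}|Q_i|_w\big)^{T_i}\ge1,\qquad\text{and}\qquad\sum_w\log H_w=O(\eta L).$$
Siegel's lemma gives a solution with $h(x)=O(\eta L)$. (If the system is trivial, take a coordinate vector.) Scale $x$ to have a coordinate equal to 1. Then
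$$\log|x|_v=O(\eta L),\qquad\sum_w\log^+|F|_w=O(\eta L).\tag{4}$$

*Step 3: $F$ vanishes to high order at $\xi$.* Give the variables in block $i$ the weight $n_i$. Let $\tau$ be a multi-index of weight less than $\sigma L/2$. Its total degree in block $i$ is then less than $T_i/2$. Let $y$ be the coefficient of $Y^\tau$ in
$$F\big(\xi(1+Y)\big)/M_0(\xi),$$
where multiplication is coordinatewise.

Write $F=\sum F_\lambda X^\lambda$. Then
$$y=\sum_\lambda F_\lambda\binom\lambda\tau\frac{\xi^\lambda}{M_0(\xi)}.$$
By (3) and (4),
$$h(y)\le2srD\kappa L+O(\eta L).\tag{5}$$

To estimate $|y|_v$, use instead $F=\sum x_MB_M$. Write
$$Q_i\big(\xi_i(1+Y_i)\big)=Q_i(\xi_i)+R_i(Y_i),\qquad R_i(0)=0.$$
Each term of $Q_i(\xi_i)$ has absolute value at most $e^{(\eta+D\kappa)n_i}$ at $v$. Therefore
$$\log|Q_i(\xi_i)|_v\le-n_i/D+(D\kappa+\eta)n_i,\qquad\log|R_i|_v\le D\kappa n_i+O(\eta n_i).$$

In the binomial expansion of $(Q_i(\xi_i)+R_i)^{T_i}$, only terms with more than $T_i/2$ factors $Q_i(\xi_i)$ can contribute to $Y^\tau$. Moreover $\big|\log|M(\xi)|_v\big|\le r\kappa L$ for every $M\in\mathcal M$. This applies to $M_0$ and to the monomial factor in each $B_M$. Using $T_in_i=\sigma L$ and $D\sigma\le1$, we get
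$$\log|y|_v\le-\frac{\sigma L}{2D}+(2r+1)\kappa L+O(\eta L).\tag{6}$$

If $y\ne0$, then Liouville's inequality, (2), (5) and (6) give
$$0\le h(y)+\log|y|_v\le-\kappa L+O(\eta L).$$
This is impossible once $\eta$ is below a computable threshold. Thus $\operatorname{ord}F\ge\sigma L/2$.

*Step 4: descent to one block.* We have $\deg_\omega F\le rDL$ and $\mathsf m(F)=O(\eta L)$, so $t(F)=O(L)$. Hence $t(F)\le A\operatorname{ord}F$ for a computable integer $A$ **independent of $\eta$**.

Put $A'=(128A)^{2^{rD}}$. Lemma 4 gives a nonconstant $G$ with $G(\xi)=0$ and $t(G)\le A'n_i$ for every block $i$ that occurs in $G$.

Choose $E>\max(D,A')$ large enough that $\eta\le1/E$ suffices for Step 3. If two blocks $i<j$ occurred in $G$, we would have $n_j\le t(G)\le A'n_i$, contrary to the spacing. So only one block $i$ occurs. Then $\deg G\le A'$, and (1) gives $h(G)\le A'\eta n_i$. ∎

## 4. From a gap principle to an algorithm

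**Proposition 8.** *Given $D$, one can compute a rational $\eta_D\in(0,1]$ such that no $\eta_D$-spaced sequence of $s^2+1$ scales carries a $(D,\eta_D)$-cancellation at each scale.*

*Proof.* Define a *$(D,\eta)$-system* to be an $\eta$-spaced sequence of $s^2+1$ scales $n_i$, with a $(D,\eta)$-cancellation $(Q_i,\xi_i,v_i)$ at each. Its total dimension is the sum of their dimensions.

By recursion on $R$, we compute for every $D$ a rational $\eta(D,R)\in(0,1]$ such that no $(D,\eta(D,R))$-system has total dimension at most $R$. Taking $R=(s^2+1)D$ then proves the proposition.

Dimensions are positive, so we may set $\eta(D,0)=1$. For $R\ge1$, write $\eta^*(D')=\eta(D',R-1)$. Compute, in this order:

1. $\kappa$ and $E$, from Lemma 7 for $D$.
2. $D_1$, from Lemma 6 for $(D,\kappa)$.
3. $D_2$, from Lemma 5 for $(D,E)$, and then $\theta=\eta^*(D_2)/D_2$.
4. $D_3=\max(E,\lceil1/\theta\rceil)$, and then $D_4$, from Lemma 6 for $(D_3,\theta/s)$.

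Set
$$\eta=\eta(D,R)=\min\Big\{\frac1E,\ \theta,\ \frac{\eta^*(D_1)}{D_1},\ \frac{\eta^*(D_4)}{ED_4}\Big\}.$$
Suppose a $(D,\eta)$-system of total dimension at most $R$ exists. In each case below we lower the dimension of one member, contradicting the definition of $\eta^*$.

*Case 1: $\big|\log|\xi_{ij}|_{v_i}\big|\ge\kappa n_i$ for some $i,j$.* Lemma 6 produces a $(D_1,\eta^*(D_1))$-system of total dimension at most $R-1$.

*Case 2: $h(\xi_i^b)\le\theta n_i$ for some $i$ and some integer vector $b$ with $0<\|b\|_\infty\le E$.* Since $\eta\le\theta\le1/D_2$, Lemma 5 applies. It produces a $(D_2,\eta^*(D_2))$-system of total dimension at most $R-1$.

*Case 3: neither holds.* Some $s+1$ of the places $v_i$ coincide. Lemma 7 gives an index $i$ and a polynomial $G$ with $G(\xi_i)=0$, $\deg G\le E$ and $h(G)\le E\eta n_i$.

Because Case 2 fails, $G$ satisfies (C2) with parameter $D_3$. For the same reason $h(\xi_{i1})>\theta n_i$, so $\log|\xi_{i1}|_w\ge\theta n_i/s$ for some $w\in S$. Condition (C3) holds at $w$ because $G(\xi_i)=0$. Thus $(G,\xi_i,w)$ is a $(D_3,E\eta)$-cancellation.

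Since $E\eta\le\eta^*(D_4)/D_4$, Lemma 6 lowers its dimension. We obtain a $(D_4,\eta^*(D_4))$-system of total dimension at most $R-1$. ∎

Everything so far is effective. The next proof is the only non-constructive step towards Theorems 1 and 3.

**Theorem 9.** *For fixed $K$ and $S$, there is a computable function $C(D)$ such that no $(D,1/C(D))$-cancellation exists at any scale $n\ge C(D)$.*

*Proof.* Define a *$D$-chain* to be a finite $\eta_D$-spaced sequence of scales, each carrying a $(D,\eta_D)$-cancellation. The empty chain is allowed.

The pairs consisting of an integer $D$ and a $D$-chain can be enumerated by an algorithm. Indeed, each inequality in (C1)–(C3) compares a real algebraic number with $e^a$ for a nonzero rational $a$. By the Hermite–Lindemann theorem equality never holds, so numerical approximation decides the comparison.

Let $\gamma(D)$ be the greatest length of a $D$-chain. Proposition 8 gives $0\le\gamma(D)\le s^2$ for all $D$. Put
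$$\gamma=\limsup_{D\to\infty}\gamma(D).$$
Then $\gamma(D)=\gamma$ for infinitely many $D$. There is also a $D_0$ such that $\gamma(D)\le\gamma$ for all $D\ge D_0$.

Build the two integers $\gamma$ and $D_0$ into the following algorithm.

> On input $D$, search for an integer $D'\ge\max(D,D_0)$ and a $D'$-chain $n_1,\dots,n_\gamma$. Output $C(D)=\lceil n_\gamma/\eta_{D'}\rceil$, where $n_0=1$ if $\gamma=0$.

The search terminates, since $\gamma(D')=\gamma$ infinitely often.

Suppose there were a $(D,1/C(D))$-cancellation at a scale $n\ge C(D)$. It would also be a $(D',\eta_{D'})$-cancellation. Then $n_1,\dots,n_\gamma,n$ would be a $D'$-chain of length $\gamma+1$. This contradicts $D'\ge D_0$. ∎

## 5. Proofs of Theorems 1 and 3

Since Γ has finite rank, we can choose $K$ and $S$ so that every element of Γ has a positive power in $U$. Enlarge Γ to the group of all algebraic numbers with this property.

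**Proof of Theorem 1(c).** Enlarge $S$ to contain the place $v$ induced by $\|\cdot\|$. On $K$, the function $|\cdot|_v$ is a fixed positive power of $\|\cdot\|$.

First suppose that $\lambda_i\in U$ and $q_i\in K[x]$. By non-degeneracy, $h(\lambda_i/\lambda_j)>0$ for $i\ne j$. Choose $D\ge k$ such that all $h(\lambda_i)\le D$ and all $h(\lambda_i/\lambda_j)\ge1/D$ for $i\neq j$. Consider
$$Q_n=\sum_iq_i(n)X_i,\qquad\xi=(\lambda_1^n,\dots,\lambda_k^n).$$
The heights of $Q_n$ and of the $q_i(n)$ are $O(\log n)$, with computable constants. So beyond a computable bound we have
$$n\ge C(D),\qquad h(Q_n)\le n/C(D),\qquad|q_i(n)|_v\ge e^{-n/D}.$$
For such $n$, conditions (C1) and (C2) hold with $\eta=1/C(D)$. By Theorem 9, (C3) fails. Hence
$$|u_n|_v>e^{-2n/D}\max_i|\lambda_i|_v^n.$$
Taking $D$ large in terms of $\varepsilon$ proves this case.

In general, let $U_0$ be the group of $j$-th powers in $U$, where $j$ is the number of roots of unity in $K$. This group is torsion-free. Find $N$ with all $\mu_i=\lambda_i^N$ in $U_0$. It suffices to treat each subsequence
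$$u_{Nn+\ell}=\sum_i\tilde q_i(n)\mu_i^n.$$
Let $K'/K$ be a Galois extension, of degree $g$, containing the coefficients of the $\tilde q_i$. Put $\rho=\max_i\|\mu_i\|$ and
$$w_n=\prod_{\phi\in\operatorname{Gal}(K'/K)}\ \sum_i\tilde q_i^{\,\phi}(n)\mu_i^n.$$
The group ring $K'[x][U_0]$ is a domain, so the product of the dominant parts of the factors is nonzero. Thus $w$ is a non-degenerate sequence of the kind already treated, and its largest characteristic roots have absolute value $\rho^g$.

Each factor is bounded above by a computable polynomial in $n$ times $\rho^n$. Apply the first case to $w$ with $\varepsilon/2$, and divide by the upper bounds for the other $g-1$ factors. ∎

**Proof of Theorem 1(a).** Split the indices into residue classes on which the sequence is identically zero or non-degenerate. This is effective, and the subsequences are Γ-sequences. Part (c), for one fixed complex absolute value, bounds the positive zeros of each non-degenerate subsequence. Applying it to the reversed sequence bounds the negative zeros. Check the remaining indices directly.

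The result is a finite set together with finitely many residue classes. Such sets can be intersected effectively, which decides the simultaneous problem. ∎

**Proof of Theorem 1(b).** A *rational zero* of an LRS $\sum q_i(n)\mu_i^n$ is a rational number $x$ such that $\sum q_i(x)\mu_i^x=0$ for some determinations of the powers. Bilu, Luca, Nieuwveld, Ouaknine and Worrell prove that the denominators of the rational zeros of a non-degenerate LRS over a number field are effectively bounded [6, Theorem 1.9 and Proposition 4.7]; see also [1, §1.3].

Every zero of $f_\ell$ in $\mathbb Q\cap\mathbb Z_p$ is a rational zero of $n\mapsto u_{Nn+\ell}$. So its denominator $b$ is prime to $p$ and lies in a computable finite set.

For each such $b$, the sequence $a\mapsto f_\ell(a/b)$ is a non-degenerate LRS of algebraic numbers. Its characteristic roots are $\exp(b^{-1}\log\lambda_i^N)$. These are $b$-th roots of the $\lambda_i^N$, so they lie in Γ, and they can be identified by p-adic approximation. Compute the integer zeros of this sequence by part (a). The set $S$ used here does not depend on $p$. ∎

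**Proof of Theorem 1(d).** We may assume that $u$ is non-degenerate. Let $d_n$ be the sum of the terms whose roots have the maximal complex modulus $\rho$. This is a real sequence. Applying (c) to it, we compute $B$ such that $u_n$ and $d_n$ are nonzero and have the same sign for all $n\ge B$.

It is decidable whether a simple integer LRS is eventually nonnegative [16]. If $u$ is not, answer no.

Otherwise, note that $d_n/\rho^n$ is almost periodic. If it were negative once, it would be negative infinitely often, and so would $u_n$. Hence $u_n>0$ for all $n\ge B$, and it remains to check $n<B$. ∎

**Proof of Theorem 3.** Put $H=\max_{i,j}h(x_i/x_j)$ and $h(a)=h(a_1:\dots:a_k)$. We can take $c(2)=1$. Let $k\ge3$ and put $c=c(k-1)\ge1$. We may assume that $H\ge1$ and $x_1=1$.

Suppose first that $h(x_i/x_j)\le H/(4c)$ for some $i\ne j$. Merge these two terms into $(a_j+a_ix_i/x_j)x_j$. The new equation has $k-1$ terms and no vanishing proper subsum. Its coefficient height is at most $h(a)+H/(4c)+1$, and its value of $H$ is at least $3H/4$. By induction,
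$$3H/4\le c\,(2+h(a))+H/4,$$
so $H\le4c(1+h(a))$.

Otherwise, put $n=\lceil H\rceil$ and $D=\max(k,8c)$. The polynomial $\sum a_iX_i$ and the point $x$ satisfy (C2), (C3) and the first condition in (C1). Theorem 9 forces $n<C(D)$ or $h(a)>n/C(D)$. So we may take $c(k)=\max(4c,C(D))$. ∎

## 6. Proof of Theorem 2

Assume $\mathrm S_p(\epsilon)$, where $\epsilon=0$ or $\epsilon=1/(2d+2)$. Fix an effective embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Call an element of $\overline{\mathbb Q}_p$ *computable* if an algorithm approximates it by algebraic numbers to any precision.

### Absorbing the counterexamples

Among all $\mathbb Q$-linearly independent tuples $z=(z_1,\dots,z_m)$ of computable elements of $\mathcal D$, including the empty tuple, choose one that minimises
$$\operatorname{trdeg}\mathbb Q(z,\exp z)-(1-\epsilon)m.$$
The minimum exists because these values are bounded below and lie in $\mathbb Z$ or $(2d+2)^{-1}\mathbb Z$. Under the full Schanuel conjecture, the empty tuple will do.

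Let $X_0$ be the $\mathbb Q$-span of $z$. Let $k_0$ be the algebraic closure of $\mathbb Q(z,\exp z)$ in $\overline{\mathbb Q}_p$.

Suppose $y_1,\dots,y_r\in\mathcal D$ are computable and $\mathbb Q$-linearly independent modulo $X_0$. Minimality gives $\operatorname{trdeg}_{k_0}k_0(y,\exp y)\ge(1-\epsilon)r$. Since the left side is an integer,
$$\operatorname{trdeg}_{k_0}k_0(y,\exp y)\ge r\qquad\text{whenever }\epsilon r<1.\tag{7}$$

A finite amount of information lets us compute exactly in $k_0$. Fix approximation programs for $z$, and a transcendence basis among the entries of $(z,\exp z)$. Represent an element of $k_0$ by its minimal polynomial over the resulting rational function field, together with an isolating disc. Arithmetic, equality testing and approximation are then effective, just as for algebraic numbers. Also store the representations of the entries of $(z,\exp z)$.

For $b\in X_0\cap\mathcal D$, some positive power of $\exp b$ is a Laurent monomial in $\exp z$. So a representation of $\exp b$ can be computed from the rational coordinates of $b$.

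### A zero test

**Lemma 10.** *Let $\epsilon n<1$. Suppose we are given a computable point $x\in\mathcal D^n$ and Laurent polynomials*
$$F_1,\dots,F_n,G\in k_0[X_1,\dots,X_n,Z_1^{\pm1},\dots,Z_n^{\pm1}].$$
*Suppose $x$ is a zero of $\Phi(X)=(F_i(X,\exp X))_i$ with invertible Jacobian. Then one can decide whether $G(x,\exp x)=0$.*

*Proof.* Approximation detects non-vanishing. In parallel, we search for a certificate of vanishing.

Using a lower bound for the Jacobian determinant and upper bounds for the Taylor coefficients, compute a polydisc $\Delta\subset\mathcal D^n$ around $x$ on which $\Phi$ is injective.

Given $0\le r\le n$, an integer $n\times r$ matrix $A$, and $b\in(X_0\cap\mathcal D)^n$, put
$$F_i^*(Y,W)=F_i(AY+b,\ W^A\exp b).$$
Here the $j$-th coordinate of $W^A\exp b$ is $\exp(b_j)\prod_lW_l^{A_{jl}}$. Define $G^*$ in the same way.

A *certificate* consists of such $r,A,b$ and the following data.

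1. A choice $H_1,\dots,H_r$ of $r$ of the $F_i^*$.
2. An approximation at which the multivariate Hensel lemma certifies a zero $y\in\mathcal D^r$ of $H(Y,\exp Y)$, with $Ay+b\in\Delta$.
3. A Laurent polynomial $V$ with $V(y,\exp y)\ne0$, and identities expressing $VF_1^*,\dots,VF_n^*,VG^*$ as members of the ideal $(H_1,\dots,H_r)$ of $k_0[Y,W^{\pm1}]$.

Valid certificates can be enumerated, using exact arithmetic in $k_0$ and numerical approximation.

If a certificate exists, then $Ay+b$ is a zero of $\Phi$ in $\Delta$, so it equals $x$. Item 3 then gives $G(x,\exp x)=0$.

Conversely, suppose $G(x,\exp x)=0$. The image of $\mathbb Zx_1+\dots+\mathbb Zx_n$ in $\overline{\mathbb Q}_p/X_0$ is a free abelian group. Lift a basis to integer combinations $y_1,\dots,y_r$ of the $x_i$. These are computable elements of $\mathcal D$. We have $x=Ay+b$, with $A$ an integer matrix of rank $r$ and $b\in(X_0\cap\mathcal D)^n$.

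By the chain rule, some $r$ of the functions $F_i^*(Y,\exp Y)$ have invertible Jacobian at $y$. Take the corresponding polynomials as $H_1,\dots,H_r$. A sufficiently close approximation to $y$ supplies item 2.

Let $\mathfrak P\subset k_0[Y,W^{\pm1}]$ be the prime ideal of polynomials vanishing at $(y,\exp y)$. The localisation at $\mathfrak P$ is a regular local ring. By (7), its dimension is at most $2r-r=r$.

The differentials of the $H_i$, taken in the $2r$ variables $(Y,W)$, are linearly independent at $(y,\exp y)$. So the $H_i$ are linearly independent modulo the square of the maximal ideal. By Nakayama's lemma they generate that maximal ideal.

All the $F_i^*$ and $G^*$ lie in $\mathfrak P$. Clearing denominators gives the polynomial $V\notin\mathfrak P$ required in item 3. ∎

### Isolating the zeros

Write an interpolant as
$$f(X)=\sum_{i=1}^k\tilde q_i(X)\exp(X\log\mu_i),$$
with $k\le d$ in case (b). This is a nonzero power series over $\mathbb Q_p$ that converges on $\mathcal O_{\mathbb C_p}$. Its coefficients and their rate of decay are computable. So the Newton polygon computes the number of zeros, with multiplicity, in any disc $a+p^j\mathcal O_{\mathbb C_p}$ with $a\in\mathbb Z$ and $j\ge0$.

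For all $e\ge1$ in parallel, use Hensel's lemma to enumerate the simple zeros $t\in\mathbb Z_p$ of $f^{(e-1)}$. For each such $t$, consider the computable point
$$x=(\log\mu_1,\dots,\log\mu_k,\ t\log\mu_1,\dots,t\log\mu_k,\ p^2t)\in\mathcal D^{2k+1}.$$
It solves the $2k+1$ equations
$$\exp x_i=\mu_i,\qquad p^2x_{k+i}=x_ix_{2k+1}\quad(1\le i\le k),\qquad f^{(e-1)}(t)=0,$$
where the last is written as a polynomial equation in $x$ and $\exp x$.

This solution is nonsingular. A tangent vector annihilated by the first $2k$ equations has $dx_i=0$ and $dx_{k+i}=x_i\,dt$ for $i\le k$. The last equation then gives $f^{(e)}(t)\,dt=0$, so $dt=0$.

Since $\epsilon(2k+1)<1$, Lemma 10 decides whether $f^{(j)}(t)=0$ for all $j<e-1$. We can therefore enumerate every zero of $f$ in $\mathbb Z_p$, together with its exact multiplicity $e$.

For each zero $t$ found, find $j$ such that $t+p^j\mathcal O_{\mathbb C_p}$ contains exactly $e$ zeros, counted with multiplicity. Mark the residue class $t+p^j\mathbb Z_p$. In parallel, mark each residue class whose disc contains no zero.

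Every point of $\mathbb Z_p$ eventually lies in a marked class. By compactness, finitely many marked classes cover $\mathbb Z_p$. We can detect this and stop.

Each marked class contains at most one zero, and any two classes are disjoint or nested. Discarding those contained in others gives the complete list of zeros, with isolating classes and multiplicities. This proves (a) and (b).

For (c), compute the rational zeros by Theorem 1(b), and check which isolating classes contain them. ∎
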